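\documentclass[a4paper,10pt]{report}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\textbf{Proof }}
\newcommand{\qd}{$\diamondsuit$\medskip}
\newcommand{\sect}[1]{\bigskip\textbf{\S#1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}

\begin{document}

\begin{center}
\textbf{Intersection bounds and the complexity of distance in the curve complex.}

[Claude. Autonomous unpublished manuscript]
\end{center}

Abstract: Along a tight multigeodesic, the intersection number with the last
vertex is bounded by an exponentially decaying multiple of the intersection
number of the two ends, with a constant polynomial in the Euler characteristic.
We prove this and use it to compute the exact distance between two explicitly
drawn curves in quasi-polynomial time, uniformly over all surfaces. The bounds
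known for earlier exact algorithms are at least exponential in the genus. When
the curves are given by binary normal coordinates we show that the distance
problem is NP-complete. Computing stable lengths is NP-hard as well.

\sect{0. Introduction.} Let $S=\Sigma-\Pi$, where $\Sigma$ is a closed connected
oriented surface of genus $g$ and $\Pi$ is a finite set with $3g+|\Pi|\geq5$. We
write $\chi=\chi(S)$, so that $|\chi|\geq2$. By a curve we mean an isotopy class
of simple loops in $S$ bounding neither a disc nor a once punctured disc. Curves
are the vertices of the curve graph $\G$, the $1$-skeleton of Harvey's curve
complex, in which distinct curves are adjacent when their geometric intersection
number $\iota$ vanishes. The path metric $d$ on $\G$ is hyperbolic [MaMi1].

Since $\G$ is locally infinite, computing $d$ requires some control on the curves
along a geodesic. Masur and Minsky [MaMi2] introduced tight multigeodesics
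$(v_i)_0^n$ and proved that only finitely many join two given curves. Shackleton
[Sha] made this effective. He found an explicit superlinear function $F$ with
$\iota(v_1,v_n)\leq F(\iota(v_0,v_n))$, bounded $\iota(v_j,v_n)$ by iterating $F$,
and deduced that $d$ is computable. Watanabe [Wa1] improved the bound to
$R^j\iota(v_0,v_n)$, where $R$ grows faster than a double exponential in $|\chi|$.
In [Wa2] he removed the dependence on $j$, at the cost of raising
$\iota(v_0,v_n)$ to a power depending on $S$.

Further distance algorithms are due to Leasure [Lea], to Webb [We1] and to
Birman, Margalit and Menasco [BMM]; see also [JM]. Bell and Webb [BW] gave one
which, on each fixed surface, takes time polynomial in the logarithm of the
lengths of the curves. All of these search through candidate curves, and the
bounds on the number of candidates are at least exponential in $|\chi|$. Indeed,
a slice of the tight geodesics can be exponentially large [We1]. Baroni's
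algorithm [Bar] is polynomial in $|\chi|$ too, but finds the distance only up to
multiplicative and additive errors polynomial in $|\chi|$.

We replace Watanabe's factor $R^j$ by $|\chi|^E2^{-j/9}$, with $E$ absolute. We
then give an exact algorithm which does not list the candidates, and whose
running time is quasi-polynomial in $|\chi|$ and the lengths of the curves. On a
fixed surface [BW] remains faster. Our last theorem shows that, unless every
problem in NP has a quasi-polynomial algorithm, no algorithm can combine our
dependence on the surface with their dependence on the curves.

\sect{1. Tight multigeodesics and the main results.} A multicurve is a non-empty
set of pairwise disjoint curves, and $\iota$ is extended additively. Two
multicurves \textit{fill} if every curve crosses one of them. This holds whenever
they contain curves at distance at least $3$. A \textit{multigeodesic} is a
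sequence of multicurves $(v_i)_0^n$ such that, for $i\neq j$, each curve of $v_i$
is at distance $|i-j|$ from each curve of $v_j$. As in [Bow1] and [Sha], it is
\textit{tight at} $v_j$, where $0<j<n$, if each curve crossing $v_j$ crosses
$v_{j-1}$ or $v_{j+1}$. Any two curves are joined by a multigeodesic tight at
every such $v_j$ [MaMi2]. We shall use the standard inequalities $d\leq\iota+1$
and, for $\iota>0$, $d\leq2\log_2\iota+2$ [Hem].

\begin{thm}\label{A}
There is a computable absolute constant $E$ with the following property. If
$(v_i)_0^n$ is a multigeodesic tight at $v_j$, then:

i). $\iota(v_j,v_n)\leq|\chi|^E\,2^{-j/9}\,\iota(v_0,v_n)$;

ii). $\iota(v_j,z)\leq|\chi|^E(\iota(v_0,z)+\iota(v_n,z))$ for every curve $z$;

iii). $\iota(v_j,z)\leq|\chi|^E(\iota(v_0,z)+\iota(v_n,z)+1)$ for every essential
simple arc $z$ with ends in $\Pi$.
\end{thm}

The constant $E$ is large and we have not tried to optimise it.

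For computation, $S$ is given by a triangulation $\Delta$ of $\Sigma$ with vertex
set $\Pi$, or with a single vertex if $\Pi$ is empty. A curve is given by its
normal coordinates, the numbers of times a normal representative meets the edges
of $\Delta$. Their sum is the \textit{weight} $w$. For curves $\alpha$ and $\beta$
we put
$$m=|\chi|+w(\alpha)+w(\beta).$$
Up to a polynomial, $m$ is the size of a drawing of $\Delta$, $\alpha$ and $\beta$.

\begin{thm}\label{B}
There is an algorithm which, given $\Delta$, $\alpha$ and $\beta$, returns
$d(\alpha,\beta)$ in time
$$m^{O((1+d(\alpha,\beta))\log m)}\leq2^{O(\log^3m)}.$$
The implied constants do not depend on the surface.
\end{thm}

\begin{thm}\label{C}
Given $\Delta$, an integer $L$, and the normal coordinates of $\alpha$ and $\beta$
in binary, it is NP-complete to decide whether $d(\alpha,\beta)\leq L$. This
remains so for closed surfaces. Under the exponential time hypothesis, no
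algorithm decides it in time $2^{o(|\chi|)}$ times a polynomial in the length of
the input.
\end{thm}

All we use of the exponential time hypothesis [IP] is that 3-SAT in $n$ variables
cannot be decided in time $2^{o(n)}$. We do not know whether the running time in
Theorem \ref{B} can be made polynomial in $m$.

\sect{2. An overview of the proofs, and the case of length two.} To prove Theorem
\ref{A}, we take a segment missing both ends of a path and bound the number of
times it meets $v_j$. We cut it into a few parts, each missing some intermediate
vertex, and induct on the length of the path (\S3). This combines two known
ideas: the trapping of one curve between parallel strands of its neighbour, from
[Sha], and the use of paths whose distant terms fill, from [We1]. Curves obtained
by surgery on the two ends then reduce the general case to paths of absolutely
bounded length (\S4 and \S5).

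For Theorem \ref{B} we keep, for each vertex of an unknown path, a short list of
candidates for its subarcs. If some candidate crosses nearly all of the next
list, a single guess about it makes progress. If none does, and the lists are not
too short, a counting argument produces a path.

For Theorem \ref{C} we force every geodesic through a prescribed sequence of
subsurfaces. Curves in these subsurfaces encode truth assignments, and
disjointness carries an assignment from each one to the next.

In \S2--\S5 we fix a complete hyperbolic metric of finite area on $S$ and realise
all curves and arcs as geodesics. A \textit{segment} is an open interval in a
curve or arc $z$, where $z$ is not a component of any multicurve under
discussion. The following is the base of the induction.

\begin{lem}\label{two}
Let $x_0,x_1,x_2$ be a multigeodesic tight at $x_1$. A segment disjoint from
$x_0\cup x_2$ meets $x_1$ at most twice.
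\end{lem}

\pf Suppose it meets $x_1$ at three consecutive points, the middle one on the
component $\gamma$. The component $U$ of $S-(x_0\cup x_2)$ containing $\gamma$ is
$\pi_1$-injective, and by tightness no curve in $U$ crosses $\gamma$. So $\gamma$
cobounds an annulus with a boundary component of $U$, and the interior of this
annulus misses $x_1$. From the middle point, in one direction, the segment enters
the annulus. It can reach the next point only by returning to $\gamma$. This gives
a bigon between geodesics, which is impossible. \qd

\sect{3. Subdividing a segment.} We need one remark about cusps. If
$u\mapsto u+1$ is a covering translation of the upper half plane, then each lift
of a simple geodesic is a vertical line or a semicircle of diameter at most $1$,
since it does not cross its translate. For a closed geodesic it is a semicircle
of diameter less than $1$.

\begin{lem}\label{cut}
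Let $x_p,\ldots,x_q$ be multicurves with $\iota(x_r,x_{r+1})=0$ for each $r$.
Suppose that $\ell=q-p\geq3$ and that $x_p$ and $x_q$ fill. From any segment $I$
disjoint from $x_p\cup x_q$ we can delete at most $14|\chi|(\ell-2)$ points so
that each remaining segment is disjoint from some $x_r$ with $p<r<q$.
\end{lem}

\pf Each component $U$ of $S-(x_p\cup x_q)$ is a disc or a once punctured disc,
with $k$ sides on $x_p$ alternating with $k$ sides on $x_q$, for some $k$. The
numbers $\chi(U)-k/2$ are non-positive and sum to $\chi$. Hence $k\leq2|\chi|+2$
for a disc and $k\leq2|\chi|$ for a punctured disc.

Let $U$ be the component containing $I$. Lift to $\tilde I\subseteq\tilde U$ in
the hyperbolic plane, and let $\tilde z$ be the line containing $\tilde I$. The
region $\tilde U$ is convex. A lift of $x_{q-1}$ meeting $\tilde I$ crosses no
lift of $x_q$, so it meets $\tilde U$ in a chord joining two $x_p$-sides. Call
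this pair of sides the type of the chord. The chords are disjoint and all cross
$\tilde z$. So, as we move along $\tilde I$, their ends move monotonically along
the two parts into which $\tilde z$ divides $\partial\tilde U$. If $k'$ sides are
available, at most two of which are divided by $\tilde z$, then the chords fall
into at most $k'+1$ consecutive runs of constant type.

If $U$ is a disc then $k'\leq k$. If $U$ is punctured, place its cusp at infinity
as in the remark above. All the chords then lie in a vertical strip of width $3$,
so $k'\leq3k+1$. In both cases there are at most $7|\chi|$ runs.

Fix a run, and let $\mu$ and $\mu'$ be the lifts of $x_p$ containing its two
sides. Let $J_{q-1}\subseteq\tilde I$ be the smallest closed interval containing
the points of the run. For $r=q-1,\ldots,p+2$, let $J_{r-1}$ be the smallest
closed interval containing all points of $J_r$ that lie on lifts of $x_{r-1}$.
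These intervals may be points or empty.

We claim that each lift of $x_r$ meeting $J_r$ crosses both $\mu$ and $\mu'$. This
is true for $r=q-1$. Assume it for $r$, and let $\lambda$ and $\lambda'$ be the
lifts of $x_r$ through the ends of $J_r$. A lift of $x_{r-1}$ meeting $J_r$
crosses neither $\lambda$ nor $\lambda'$. Either it equals one of them, or it
passes through the quadrilateral bounded by $\lambda,\mu,\lambda',\mu'$ and must
leave through $\mu$ and $\mu'$. This proves the claim. As $x_{p+1}$ does not cross
$x_p$, it follows that $J_{p+1}$ is empty.

Delete the ends of $J_{p+2},\ldots,J_{q-1}$, for every run. A remaining segment
lying in no $J_{q-1}$ misses $x_{q-1}$. Any other lies in some $J_r-J_{r-1}$ and
misses $x_{r-1}$. \qd

For $p<j<q$, call a sequence of multicurves $x_p,\ldots,x_q$ \textit{admissible
at} $j$ if consecutive terms have zero intersection number, if
$x_{j-1},x_j,x_{j+1}$ is a multigeodesic tight at $x_j$, and if $x_r$ and $x_s$
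fill whenever $r<j<s$ and $s-r\geq3$. Put
$$K_\ell=3\,(15|\chi|)^{\ell-2}\,(\ell-2)!.$$

\begin{prop}\label{local}
If $x_p,\ldots,x_q$ is admissible at $j$ and $\ell=q-p$, then
$$\iota(x_j,z)\leq K_\ell\,(\iota(x_p,z)+\iota(x_q,z))$$
for every curve $z$. The same holds for arcs, with $1$ added inside the bracket.
\end{prop}

\pf We first show that $|I\cap x_j|+1\leq K_\ell$ for each segment $I$ disjoint
from $x_p\cup x_q$. For $\ell=2$ this is Lemma \ref{two}. For $\ell\geq3$, Lemma
\ref{cut} divides $I$ into at most $15|\chi|(\ell-2)$ segments $I_t$, each missing
some $x_r$ with $p<r<q$. If $r=j$ then $I_t\cap x_j$ is empty. Otherwise we apply
the inductive hypothesis to $x_r,\ldots,x_q$ or to $x_p,\ldots,x_r$. Allowing for
the deleted points,
$$|I\cap x_j|+1\leq\sum_t(|I_t\cap x_j|+1)\leq15|\chi|(\ell-2)K_{\ell-1}=K_\ell.$$

Suppose $z$ is not a component of any $x_r$, and cut it at its points on
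$x_p\cup x_q$. Summing over the resulting segments gives the inequality, unless
$z$ is a curve with no such point. In that case $\ell=2$, and $\iota(x_j,z)=0$ by
tightness.

If $z$ is a component of some $x_r$, choose a curve $y$ crossing $z$ and apply the
inequality to the Dehn twisted curves $T_z^ky$ for large $k$. Now use
$\iota(x,T_z^ky)/k\to\iota(y,z)\iota(x,z)$ [FM, Proposition 3.4]. \qd

\sect{4. Surgery on the ends of a geodesic.} The curves in this section are
variants of those in [Lea], [We2], [PS] and [Vok], and the thin triangles argument
is the one used in [PS] and [Vok]. We give the details because we need punctures,
and a sequence whose intersection numbers halve.

Let $I$ and $J$ be compact subarcs of distinct curves, with $|I\cap J|=3$. A curve
is \textit{obtained from} $(I,J)$ if it is represented by a closed path in the
graph $I\cup J$ using no edge twice.

\begin{lem}\label{three}
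Some curve is obtained from $(I,J)$.
\end{lem}

\pf Trim $I$ and $J$ so that their ends lie in $I\cap J$. The graph $I\cup J$ then
has three vertices, four edges and no separating edge. If its regular
neighbourhood is a one-holed torus, some embedded cycle is non-separating and will
do. Otherwise the neighbourhood is a pair of pants, and no boundary component runs
along an edge twice.

Suppose each boundary component bounds a disc with at most one puncture. As $S$ is
not a sphere with at most three punctures, one of these discs contains $I\cup J$.
So $I\cup J$ lifts to the hyperbolic plane, or to its quotient by a parabolic
$u\mapsto u+1$. Two lines in the plane meet at most once, and the images in the
quotient of two semicircles of diameter less than $1$ meet at most twice. This
contradicts $|I\cap J|=3$. \qd

We use the following criterion of Bowditch [Bow2, Proposition 3.1]. Suppose each
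pair of vertices $a,b$ of a connected graph lies in a chosen connected subgraph
$\mathcal L(a,b)$. Suppose that $\mathcal L(a,b)$ has diameter at most $h$ when
$d(a,b)\leq1$, and always lies in the $h$-neighbourhood of
$\mathcal L(a,c)\cup\mathcal L(c,b)$. Then the Hausdorff distance from
$\mathcal L(a,b)$ to any geodesic joining $a$ and $b$ is bounded by an explicit
function of $h$.

\begin{lem}\label{guide}
There is a computable absolute integer $D$ such that any curves $a,b$ with
$N=\iota(a,b)>0$ are joined by a sequence of curves $a=\gamma_0,\ldots,\gamma_t=b$
for which:

i). $d(\gamma_k,\gamma_{k+1})\leq9$;

ii). $\iota(\gamma_k,z)\leq\iota(a,z)+\iota(b,z)$ for every curve or arc $z$;

iii). $\iota(\gamma_k,b)\leq2^{3-k}N$;

iv). every vertex of every geodesic from $a$ to $b$ is within $D$ of some
$\gamma_k$.
\end{lem}

\pf For a subarc $I\subseteq a$ with $s=|I\cap b|\geq3$, let $\Gamma(I)$ be the set
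of curves obtained from pairs $(I,J)$ with $J\subseteq b$. We estimate intersection
numbers using a thin disc around $I$. If two closed paths pass through this disc
$u$ and $u'$ times, we may straighten them so that they cross at most $uu'$ times
inside it. Outside it, shared arcs can be made parallel. Each $\gamma\in\Gamma(I)$
passes through the disc at most twice, so $\iota(\gamma,b)\leq2s$.

Let $I'\subseteq I$ be a subarc containing $s'=\max(3,\lceil s/2\rceil)$ points of
$b$. There are $s'$ minimal subarcs $J'\subseteq b$ meeting $I'$ three times, and
each point of $b\cap(I-I')$ lies on two of them. So some $J'$ meets $I-I'$ at most
twice. A curve $\gamma'$ obtained from $(I',J')$ passes through the disc around $I$
at most four times. Hence $\iota(\gamma,\gamma')\leq8$ and $d(\gamma,\gamma')\leq9$
for each $\gamma\in\Gamma(I)$. Repeating until $s=3$, we join any
$\gamma\in\Gamma(I)$ to $b$ by steps of length at most $9$.

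If $N\leq2$ we take $t=1$. Otherwise we start this process at some
$\gamma_1\in\Gamma(I)$, where $I$ contains all of $a\cap b$, so that
$\iota(a,\gamma_1)\leq2$. This gives i). Each $\gamma_k$ runs over each edge of
$a\cup b$ at most once, which gives ii). For $0<k<t$, the arc defining $\gamma_k$
contains $\max(3,\lceil2^{1-k}N\rceil)$ points of $b$. This is at most $2^{2-k}N$,
because we stop on first reaching $3$, and iii) follows.

For iv), let $\Theta(a,b)$ consist of $a$, $b$ and all curves obtained from pairs
of their subarcs. Let $\mathcal L(a,b)$ be the subgraph spanned by the vertices
within $4$ of $\Theta(a,b)$. By the above it is connected. If $d(a,b)\leq1$ then
$\Theta(a,b)=\{a,b\}$.

Let $\gamma$ be obtained from $(I,J)$, with $I\subseteq a$ and $J\subseteq b$, and
let $c$ be a third curve. If $c$ meets each of $I$ and $J$ at most twice, then
$\iota(\gamma,c)\leq4$. Otherwise take a minimal subarc $K\subseteq c$ meeting one
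of them, say $I$, three times. It meets $J$ at most three times. So a curve
$\gamma'\in\Theta(a,c)$ obtained from $(I,K)$ has $\iota(\gamma,\gamma')\leq4+3$.
Thus the criterion holds with $h=10$, and gives an absolute integer bound $D_0$ on
the Hausdorff distance.

Project each $\gamma_k$ to a nearest vertex of a given geodesic from $a$ to $b$.
Consecutive projections are at most $2D_0+9$ apart, so $D=2D_0+5$ will do. \qd

\sect{5. Proof of Theorem \ref{A}.} Choose curves $u_r\in v_r$. They form a
geodesic from $a=u_0$ to $b=u_n$. Take the sequence $(\gamma_k)$ of Lemma
\ref{guide}.

We build a short sequence through $v_j$. If $j\leq D+2$, its left half is
$v_0,\ldots,v_j$. Otherwise choose $\gamma_k$ within $D$ of $u_{j-D-2}$. The left
half is then a geodesic from $\gamma_k$ to $u_{j-D-2}$, followed by
$v_{j-D-1},\ldots,v_j$. Build the right half symmetrically, and index the whole as
$x_p,\ldots,x_q$ with $x_j=v_j$. Then $q-p\leq4D+4$.

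The term $x_{j-1}$ contains a curve within $j-1$ of $a$, and each earlier term
contains one within $j-2$ of $a$. Likewise $x_{j+1}$ contains a curve within
$n-j-1$ of $b$, and each later term contains one within $n-j-2$ of $b$. Since
$d(a,b)=n$, any $x_r$ and $x_s$ with $r<j<s$ and $s-r\geq3$ contain curves at
distance at least $3$. So the sequence is admissible at $j$, and Proposition
\ref{local} applies with the constant $K_{4D+4}$. As $|\chi|\geq2$, any absolute
multiple of this constant is at most an absolute power of $|\chi|$. Parts ii) and
iii) now follow from Lemma \ref{guide}ii).

For i), take $z=b$. If $x_p$ or $x_q$ is one of the chosen $\gamma_k$, then
$9k\geq d(a,\gamma_k)\geq j-2D-2$. By Lemma \ref{guide}iii), its intersection
number with $b$ is at most
$$2^{3+(2D+2-j)/9}\,\iota(v_0,b).$$
The same bound holds for $x_p=v_0$ when $j\leq D+2$, and trivially for $x_q=v_n$.
We apply Proposition \ref{local} and sum over the choices of $b\in v_n$. \qd

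\sect{6. The proof of Theorem \ref{B}.} We first reduce to punctured surfaces.

\begin{lem}\label{closed}
Suppose $\Pi=\emptyset$ and let $*$ be the vertex of $\Delta$. In time $m^{O(1)}$
we can isotope $\beta$ to a loop $\beta'$ of weight $m^{O(1)}$ in minimal position
with $\alpha$. If $\beta'$ meets $\alpha$, then their distance in the curve graph of
$\Sigma-\{*\}$ equals $d(\alpha,\beta)$.
\end{lem}

\pf Draw the curves with at most $m^2$ crossings. Remove innermost bigons one at a
time, replacing the side on $\beta$ by an arc parallel to the side on $\alpha$. Each
move adds at most $w(\alpha)$ to the weight.

Filling in $*$ takes curves to curves and does not increase distance. Conversely,
two crossing loops in minimal position are both geodesic in some hyperbolic metric
on $\Sigma$. Realise a shortest path from $\alpha$ to $\beta'$ by geodesics in this
metric. A small isotopy supported near $*$ moves them all off $*$. \qd

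If $\beta'$ misses $\alpha$, the distance is $0$ or $1$ according to whether they
cobound an annulus. Otherwise we normalise $\beta'$ in $\Sigma-\{*\}$ and work
there. Applying Theorem \ref{A}iii) to each edge of $\Delta$, we obtain the
following for every surface.

\begin{cor}\label{weight}
There is an explicit $M=m^{O(1)}$ such that $\alpha$ and $\beta$ are joined by a
geodesic all of whose vertices have normal representatives of weight at most $M$.
\end{cor}

For the rest of this section $\Pi\neq\emptyset$ and $\alpha\neq\beta$. Fix $n$ with
$1\leq n\leq4\log_2m+2$. We describe a test which succeeds if $d(\alpha,\beta)=n$
and fails if $d(\alpha,\beta)>n$. The distance is then the first $n$ for which it
succeeds. We may assume that $M$ exceeds $10$, $n$ and the number of edges of
$\Delta$.

On each edge, mark $M^2$ consecutive blocks of $n+1$ points, and colour the points
of each block $0,\ldots,n$. There are at most $M^3$ points of each colour. An
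\textit{open piece} of colour $i$ is a normal path, made of at most $M$ normal arcs,
from one point of colour $i$ to a different one. It need not be embedded, and we
record only its ends and its sequence of normal arc types. Distinct open pieces
with the same ends are not homotopic in $S$ relative to their ends, since they lift
to distinct reduced paths in the tree dual to $\Delta$. A \textit{closed piece} is a
curve of weight at most $M$. It has no ends and may be given any colour.

Pieces $P$ and $Q$ of consecutive colours are \textit{compatible} if they have
disjoint embedded normal representatives. Let $Z$ be the set of their ends, so
$|Z|\leq4$. A \textit{placement} of $P$ relative to $Z$ is an embedded normal
representative whose interior misses $Z$, taken up to isotopies which preserve each
edge and fix $Z$.

\begin{lem}\label{place}
A piece has at most $M^5$ placements relative to $Z$. Compatibility can be decided
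in time $M^{O(1)}$.
\end{lem}

\pf The piece determines the number of normal arcs of each type, and the side on
which it leaves each of its ends. For each $z\in Z$, record how many of its points
precede $z$ on the edge containing $z$. These data determine the placement, since
disjoint normal arcs of given types can be drawn in a triangle in only one way.
There are at most $(M+2)^4\leq M^5$ records. In the same way there are $O(M^4)$
candidates for an embedded drawing of $P\cup Q$, and we can trace each of them. \qd

A \textit{loop} is a pair $(P,P')$ such that either $P=P'$ is a closed piece, or
$P$ and $P'$ are open pieces with the same initial and the same final point and
$P'P^{-1}$ is a hyperbolic element of $\pi_1S$. In both cases the loop determines a
closed geodesic, which need not be simple.

\begin{lem}\label{loop}
Any $2M+2$ open pieces with the same initial and the same final point contain a
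loop.
\end{lem}

\pf Suppose not. Fix one of the pieces, $P_0$, and consider the distinct elements
$PP_0^{-1}$ of $\pi_1S$. They include the identity, and the quotient of any two is
parabolic. Suppose two non-trivial ones, $A$ and $B$, have different fixed points.
After conjugation,
$A=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$B=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$. The trace of
$AB^{-1}$ is $2-xy$, so $xy=4$. Then $A$ and $B$ generate the group of a thrice
punctured sphere. This has area $2\pi$ and cannot cover $S$, whose area is at least
$4\pi$.

So all the elements lie in one cyclic group, whose generator translates the dual
tree by at least $1$. The lifts of our pieces from a common point end at distinct
points of one orbit of this group, pairwise within $2M$ in the tree. There are at
most $2M+1$ such points, a contradiction. \qd

Put $T=M^{42}$. The next proposition lets us stop without having identified any
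particular geodesic. The counting in its proof is that of K\H{o}v\'ari, S\'os and
Tur\'an [KST].

\begin{prop}\label{dense}
For $0\leq i\leq n$, let $\PP_i$ consist either of one closed piece or of at least
$T$ open pieces, of colour $i$, with $\PP_0=\{\alpha\}$ and $\PP_n=\{\beta\}$.
Suppose that, for $i<n$, each member of $\PP_i$ is compatible with at least
$|\PP_{i+1}|/M$ members of $\PP_{i+1}$. Then $d(\alpha,\beta)\leq n$.
\end{prop}

\pf For each compatible pair $P,Q$ fix disjoint representatives. Let $\pi(P;Q)$ and
$\pi(Q;P)$ be the resulting placements of $P$ and of $Q$. Say that $Q\in\PP_{i+1}$
\textit{avoids} a loop $(P,P')$ in $\PP_i$ if $Q$ is compatible with $P$ and $P'$,
and $\pi(Q;P)=\pi(Q;P')$.

We choose inductively a loop in each $\PP_i$ which, for $i<n$, is avoided by at
least $M^{-18}|\PP_{i+1}|$ members of $\PP_{i+1}$. We start with $(\alpha,\alpha)$.
Suppose $(P,P')$ has been chosen in $\PP_i$. If $\PP_{i+1}=\{Q\}$, then $Q$ avoids
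$(P,P')$ and we choose $(Q,Q)$, which has the required property by hypothesis.

Otherwise at least $M^{24}$ open pieces $Q$ avoid $(P,P')$. Sort them by their ends
and by the two placements $\pi(P;Q)$ and $\pi(P';Q)$. There are at most
$M^6M^{10}$ classes, so some class contains a set $\QQ$ of exactly $M^8$ pieces.
There are at least $M^7|\PP_{i+2}|$ compatible pairs in $\QQ\times\PP_{i+2}$. Hence
at least $|\PP_{i+2}|/(2M)$ pieces $R\in\PP_{i+2}$ have at least $M^7/2$ partners in
$\QQ$. For such an $R$, at least $M^2/2\geq2M+2$ partners $Q$ give the same
placement $\pi(R;Q)$. By Lemma \ref{loop}, $R$ avoids a loop in $\QQ$. There are at
most $M^{16}$ loops in $\QQ$, so one of them is avoided by at least
$M^{-18}|\PP_{i+2}|$ pieces. We choose that one.

Let $(P,P')$ and $(Q,Q')$ be consecutive chosen loops, and let $Z$ be the set of
their ends. We claim that their closed geodesics do not cross. This is clear if $Z$
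is empty. Otherwise note that, by construction, each of the four pieces has the same
placement against both of its partners. Straighten these placements in a complete
hyperbolic metric of finite area on $S-Z$. Disjoint pairs stay disjoint, so
$P\cup P'$ becomes disjoint from $Q\cup Q'$. The two loops thus have disjoint
representatives in $S$, which proves the claim.

We now have closed geodesics $\alpha=g_0,g_1,\ldots,g_n=\beta$, which we may take to
be primitive, with no crossing between consecutive ones. Suppose $g_i$ is not
simple. Then it has a regular neighbourhood $V$ disjoint from $g_{i-1}$ and
$g_{i+1}$. A disc with at most one puncture contains no closed geodesic. So if every
component of $\partial V$ bounded such a disc, these discs would make up $S-V$, and
one of them would contain $g_{i-1}$, which is absurd. Hence some component of
$\partial V$ is a curve, and we replace $g_i$ by its geodesic. Doing this for each
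$i$ in turn gives curves of which consecutive ones are equal or adjacent. \qd

The test is a branching procedure. Its rule for adopting or discarding a piece
follows the container method of Kleitman and Winston [KW], and the doubling of
lengths was suggested by [FGT].

Start with $\PP_0=\{\alpha\}$ and $\PP_n=\{\beta\}$. For $0<i<n$, let $\PP_i$ list
the open pieces of colour $i$ made of one normal arc, and set $k_i=0$. Repeatedly
perform the first of the following steps that applies, taking the first eligible $i$
and $P$ in some fixed order.

\begin{enumerate}
\item Suppose a list $\PP_i$ of open pieces has fewer than $T$ members. If
$2^{k_i}<M$, add to it all open pieces which are concatenations of two of its
members, and increase $k_i$ by one. Otherwise \textit{close} the list: choose two
members which concatenate to a closed piece, and replace the list by that piece.
\item Suppose some $P\in\PP_i$, with $i<n$, is compatible with fewer than
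$|\PP_{i+1}|/M$ members of $\PP_{i+1}$. Choose either to \textit{discard} $P$,
deleting it from $\PP_i$, or to \textit{adopt} it, deleting from $\PP_{i+1}$ all
members not compatible with $P$.
\item Accept.
\end{enumerate}

A run is abandoned if a list becomes empty or cannot be closed when required. The
test tries all runs and succeeds if one accepts. By Proposition \ref{dense}, success
implies $d(\alpha,\beta)\leq n$.

Let us count the runs. No list ever has more than $T^2=M^{84}$ members. Step 1 is
applied to each list $O(\log M)$ times, and divides its history into $O(\log M)$
phases. In each phase the list shrinks at most $T^2$ times. At most $84$ of these are
due to adoptions, since each adoption divides its size by more than $M$. Every use of
step 2 shrinks some list. So a run has $M^{O(1)}$ steps, of which $O(n\log M)$ are
adoptions. It is determined by the times of its adoptions and by at most $n$ closings,
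each with at most $T^2$ options. Hence there are $M^{O(n\log M)}$ runs, and by Lemma
\ref{place} each takes time $M^{O(1)}$.

Finally, suppose $d(\alpha,\beta)=n$. Take a geodesic $c_0,\ldots,c_n$ as in Corollary
\ref{weight}. Draw it normally, with consecutive curves disjoint and with no crossing
on an edge. Each edge is met at most $M^2$ times, so after an isotopy each $c_i$ meets
the edges only at points of colour $i$.

Consider the run which adopts $P\in\PP_i$ exactly when $P$ is represented by $c_i$ or
by a subarc of $c_i$, and which closes $\PP_i$ to $\{c_i\}$. Until it is closed,
$\PP_i$ contains every piece represented by a subarc of $c_i$ with at most $2^{k_i}$
normal arcs. Indeed, step 1 preserves this property, such a piece is never discarded,
and it is compatible with everything adopted from $\PP_{i-1}$. When $2^{k_i}\geq M$ the
curve $c_i$ is a concatenation of two such pieces, since a closed normal path of weight
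one is peripheral. So the closing is available. This run is never abandoned, and
therefore accepts.

Since $M=m^{O(1)}$ and $n=O(\log m)$, Theorem \ref{B} follows. \qd

\sect{7. The proof of Theorem \ref{C}.} The geodesic of Corollary \ref{weight} has
$O(\log m)$ vertices, each described by $O(|\chi|\log m)$ bits. In time polynomial in
$|\chi|$ and $\log m$ one can check that a normal multicurve is connected [AHT], and
compute the intersection number of two normal curves [Lac, Theorem 1.1]. A connected
normal loop represents a curve unless it is the link of a vertex. So the problem is in
NP.

For hardness we reduce from 3-SAT. Fix a formula $\Phi$ in variables $x_1,\ldots,x_n$,
with $n\geq2$. In this section ``polynomial'' refers to the size of $\Phi$.

A \textit{necklace} is the graph with vertex set $\mathbb Z/n$ and with two edges
$e_l^0,e_l^1$ from $l$ to $l+1$, for each $l$. Take three disjoint necklaces and thicken
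them to an oriented surface. A band joining two different boundary components reduces
their number by one. So by adding $O(n)$ \textit{extra} edges we obtain a graph $G$
whose thickening $R$ is connected and has one boundary component. For $s\in\{1,2,3\}$
and $x\in\{0,1\}^n$, let $C(s,x)$ be the cycle $e_1^{x_1}\cdots e_n^{x_n}$ in necklace
$s$.

We count $\partial R$ as a curve in $R$. A curve in $R$ \textit{uses} the edges of its
cyclically reduced path in $G$. A \textit{rule} is a set of ordered pairs $(e,e')$ of
edges of $G$, and for such a pair we say that $e$ \textit{blocks} $e'$. A curve $c'$
\textit{may follow} $c$ if no edge used by $c$ blocks an edge used by $c'$. We need two
kinds of rule, each with $O(n)$ pairs. In both, the blocking edge $e_l^\epsilon$ ranges
over all three necklaces.

\begin{itemize}
\item $\mathrm{Guess}(k)$. For $l\neq k$, the edge $e_l^\epsilon$ blocks
$e_l^{1-\epsilon}$ in the first necklace. The edge $e_k^\epsilon$ blocks all edges
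outside the first necklace.
\item $\mathrm{Test}(\lambda_1,\lambda_2,\lambda_3)$, for literals $\lambda_s$. The edge
$e_l^\epsilon$ blocks $e_l^{1-\epsilon}$ in every necklace. If $x_l$ occurs among the
literals, then $e_l^\epsilon$ also blocks the extra edges, and blocks all of necklace $s$
whenever $x_l=\epsilon$ makes $\lambda_s$ false.
\end{itemize}

Let $\rho_1,\ldots,\rho_L$ be the following sequence. For each $k$ in turn take
$\mathrm{Guess}(k)$ and then $\mathrm{Test}(x_k,\neg x_k,\neg x_k)$. Next take the test
of each clause of $\Phi$. Finish with the empty rule.

\begin{lem}\label{sat}
The formula $\Phi$ is satisfiable if and only if there are curves
$C(1,0)=c_0,c_1,\ldots,c_L=C(1,0)$ in $R$ such that each $c_i$ may follow $c_{i-1}$
under $\rho_i$.
\end{lem}

\pf Under a test, the curves that may follow $C(s,x)$ are the $C(s',x)$ for which $x$
satisfies $\lambda_{s'}$. Under $\mathrm{Guess}(k)$, they are the two cycles $C(1,x')$
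with $x'_l=x_l$ for $l\neq k$, and some curves using both $e_k^0$ and $e_k^1$. Nothing
may follow the latter under $\mathrm{Test}(x_k,\neg x_k,\neg x_k)$. So $c_{2n}$ has the
form $C(s,x)$, and every $x$ can occur. The sequence can be continued through the clause
tests exactly when $x$ satisfies $\Phi$. The last rule imposes no condition. \qd

Embed $R$ in a closed surface $\Sigma$ of genus $g$, and let $X$ be the closure of its
complement. Choose a one-vertex triangulation $\Delta$, with its vertex $*$ in the
interior of $R$ and off $G$.

\begin{lem}\label{rule}
For a suitable $g=O(n)$, we can construct in polynomial time piecewise linear
homeomorphisms $\phi_i$ of $\Sigma$, fixing $*$, with the following property. For curves
$c,c'$ in $R$ we have $c\neq\phi_i(c')$, and $\iota(c,\phi_i(c'))=0$ if and only if $c'$
may follow $c$ under $\rho_i$.
\end{lem}

\pf Take $G$ and a second copy $G'$. For each $(e,e')\in\rho_i$, make the edge $e$ of $G$
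cross the edge $e'$ of $G'$ transversely at a new vertex. Thicken the resulting graph $W$
to an oriented surface. Along its whole boundary attach one connected surface of genus at
least $2$. As $W$ has $O(n)$ edges, we can choose this genus so that the closed surface
$\Sigma_i$ has genus $g=O(n)$, independent of $i$.

Let $c$ and $c'$ be cyclically reduced paths in $G$ and $G'$. They are reduced in $W$ and
share no edge, so they are not homotopic. If $c'$ may follow $c$, they are disjoint. If
not, two of their lifts to the universal cover of a component of $W$, which is a planar
tree, cross at their only common point. Their intersection number is then positive. These
conclusions persist in $\Sigma_i$, since the attached surface is neither a disc nor an
annulus.

Thin neighbourhoods of $G$ and $G'$ in $\Sigma_i$ are copies of $R$. The complement of
each has one boundary component and is homeomorphic to $X$. So both identifications with
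$R$ extend to homeomorphisms $\psi,\psi':\Sigma\to\Sigma_i$. To construct them, cone off
the boundaries of the complements, cut along canonical systems of loops based at the cone
points, and match the resulting polygons. Such a system on a triangulated closed oriented
surface can be found in polynomial time [LPVV]. Let $\phi_i$ be $\psi^{-1}\psi'$, adjusted
by an isotopy along an arc so as to fix $*$. \qd

We recall two results. For curves $y,y'$ cutting $X$, let $d_X(y,y')$ be the diameter of
the union of their subsurface projections to the curve graph of $X$ [MaMi2]. The bounded
geodesic image theorem, in the uniform form of [We2], gives an absolute constant $B$ such
that $d_X(y,y')\leq B$ whenever $y$ and $y'$ are joined by a geodesic all of whose
vertices cut $X$. Gadre and Tsai [GT, Theorem 5.1] show that each pseudo-Anosov map of $X$
has stable length at least $\epsilon_0/\chi(X)^2$ on the curve graph of $X$, for an
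explicit absolute $\epsilon_0>0$.

Let $f$ be a product of $O(g)$ Dehn twists in standard curves of $X$ which is pseudo-Anosov
on $X$ [Pen]. It is the identity on $R$. By Lemma \ref{rule}, all the curves
$\phi_i^{\pm1}(\partial R)$ cut $X$. They have polynomial weight, so their projections
have polynomial intersection numbers and are a polynomial distance apart. Since
$d_X(y,f^\kappa y')\geq\kappa\epsilon_0/\chi(X)^2-d_X(y,y')$, we can compute a
polynomially bounded $\kappa$ such that
$$d_X(\phi_i^{-1}(\partial R),f^\kappa\phi_j(\partial R))>4B\quad\text{for all }i,j.$$
Put $h_0=\mathrm{id}$ and $h_i=h_{i-1}f^\kappa\phi_i$. Write $R_i=h_i(R)$ and
$X_i=h_i(X)$, and set
$$\alpha=C(1,0),\qquad\beta=h_L(\alpha).$$

For curves $c,c'$ in $R$, the pair $h_{i-1}(c),h_i(c')$ is the image of $c,\phi_i(c')$
under $h_{i-1}f^\kappa$. So no curve lies in both $R_{i-1}$ and $R_i$, and $h_{i-1}(c)$ is
adjacent to $h_i(c')$ exactly when $c'$ may follow $c$ under $\rho_i$. Moreover
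$d_{X_i}(\partial R_{i-1},\partial R_{i+1})>4B$ for $0<i<L$. The next lemma is a familiar
use of large projections.

\begin{lem}\label{force}
Every geodesic from $\alpha$ to a curve in $R_i$ contains distinct vertices lying in
$R_0,R_1,\ldots,R_i$, in this order.
\end{lem}

\pf This is clear for $i\leq1$. Assume it for some $i\geq1$. A curve fails to cut $X_i$
exactly when it lies in $R_i$. Take a geodesic from $\alpha$ to a nearest curve in $R_i$.
It has a vertex $y$ in $R_{i-1}$ before its last, and all vertices up to $y$ cut $X_i$. So
$d_{X_i}(\alpha,y)\leq B$.

Let $y'$ be any curve in $R_{i+1}$. The curves $y$ and $y'$ are equal or adjacent to
$\partial R_{i-1}$ and $\partial R_{i+1}$ respectively, and all four cut $X_i$. Hence
$d_{X_i}(\alpha,y')>4B-3B=B$. So every geodesic from $\alpha$ to $y'$ has a vertex in
$R_i$, which is not $y'$. Apply the inductive hypothesis to the part ending at that
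vertex. \qd

Thus $d(\alpha,\beta)\geq L$, with equality exactly when there are curves as in Lemma
\ref{sat}. That is, $d(\alpha,\beta)\leq L$ if and only if $\Phi$ is satisfiable.

It remains to find the coordinates of $\beta$. The map $h_L$ is a composition of
polynomially many maps $f$ and $\phi_i$. Each acts on the free group
$\pi_1(\Sigma-\{*\})$ by a substitution of polynomial size. So we have a straight-line
program of polynomial size for a closed path representing $\beta$ in the graph dual to
$\Delta$. A program for the cyclic reduction of such a word can be computed in polynomial
time [Loh], [Sch]. The reduced path is the normal representative of $\beta$ in
$\Sigma-\{*\}$, and counting its letters gives the coordinates in binary.

This proves NP-hardness. Since $|\chi|=O(n)$, an algorithm as in the last sentence of
Theorem \ref{C} would decide 3-SAT in time $2^{o(n)}$. \qd

\sect{8. The complexity of stable lengths.} The stable length of a mapping class $h$ is
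$\|h\|=\lim d(\alpha,h^r\alpha)/r$. Shackleton [Sha] showed how to compute it from a
certain constant of the surface, Webb [We1] computed it outright, and Bell and Webb [BW]
did so in polynomial time on each fixed surface. Our construction shows that the last
result cannot be made uniform in the surface unless $\mathrm P=\mathrm{NP}$.

\begin{thm}
It is NP-hard to compute $\|h\|$, given a closed surface and a pseudo-Anosov class $h$
written as a composition of piecewise linear homeomorphisms. With binary coordinates, it is
also NP-hard to compute $d(\alpha,\beta)$ to within any fixed additive error.
\end{thm}

\pf Replace the empty rule $\rho_L$ by the rule in which every edge blocks every edge
outside $C(1,0)$. Under this rule, $C(1,0)$ and no other curve may follow any given curve.
The construction of \S7 goes through with $g=O(n^2)$. Repeat the rules periodically and put
$h=h_L$, so that $h_{rL}=h^r$. Lemma \ref{force} then holds for all $i$.

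If $\Phi$ is satisfiable, then $d(\alpha,h^r\alpha)=rL$ and $\|h\|=L$. Suppose it is not.
On a geodesic from $\alpha$ to $h^r\alpha$, take vertices $y_i$ in $R_i$ as in Lemma
\ref{force}. For $1\leq t<r$, the vertices $y_{tL-1},y_{tL},\ldots,y_{tL+L-1}$ cannot be
consecutive. If they were, the first step would force $y_{tL}=h^t\alpha$, and the others
would give a satisfying assignment as in Lemma \ref{sat}. Hence
$d(\alpha,h^r\alpha)\geq rL+r-1$ and $\|h\|\geq L+1$.

In both cases $\|h\|>0$, so $h$ is pseudo-Anosov. This proves the first assertion, and a
large fixed $r$ gives the second. \qd

\bigskip\textbf{References.}

[AHT] I. Agol, J. Hass, W. Thurston, \textit{The computational complexity of knot genus and spanning area} : Trans. Amer. Math. Soc. \textbf{358} (2006).

[Bar] F. Baroni, \textit{Uniformly polynomial-time classification of surface homeomorphisms} : Math. Ann. \textbf{392} (2025).

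[BMM] J. Birman, D. Margalit, W. Menasco, \textit{Efficient geodesics and an effective algorithm for distance in the complex of curves} : Math. Ann. \textbf{366} (2016).

[Bow1] B. H. Bowditch, \textit{Tight geodesics in the curve complex} : Invent. Math. \textbf{171} (2008).

[Bow2] B. H. Bowditch, \textit{Uniform hyperbolicity of the curve graphs} : Pacific J. Math. \textbf{269} (2014).

[BW] M. C. Bell, R. C. H. Webb, \textit{Polynomial-time algorithms for the curve graph} : arXiv:1609.09392.

[FGT] S. Fenner, R. Gurjar, T. Thierauf, \textit{Bipartite perfect matching is in quasi-NC} : Proc. STOC (2016).

[FM] B. Farb, D. Margalit, \textit{A primer on mapping class groups} : Princeton University Press (2012).

[GT] V. Gadre, C.-Y. Tsai, \textit{Minimal pseudo-Anosov translation lengths on the complex of curves} : Geom. Topol. \textbf{15} (2011).

[Hem] J. Hempel, \textit{3-manifolds as viewed from the curve complex} : Topology \textbf{40} (2001).

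[IP] R. Impagliazzo, R. Paturi, \textit{On the complexity of $k$-SAT} : J. Comput. System Sci. \textbf{62} (2001).

[JM] X. Jin, W. Menasco, \textit{Super efficiency of efficient geodesics in the complex of curves} : arXiv:2008.09665.

[KST] T. K\H{o}v\'ari, V. T. S\'os, P. Tur\'an, \textit{On a problem of K. Zarankiewicz} : Colloq. Math. \textbf{3} (1954).

[KW] D. J. Kleitman, K. J. Winston, \textit{On the number of graphs without 4-cycles} : Discrete Math. \textbf{41} (1982).

[Lac] M. Lackenby, \textit{Some fast algorithms for curves in surfaces} : arXiv:2401.16056.

[Lea] J. Leasure, \textit{Geodesics in the complex of curves of a surface} : PhD thesis (2002).

[Loh] M. Lohrey, \textit{Word problems and membership problems on compressed words} : SIAM J. Comput. \textbf{35} (2006).

[LPVV] F. Lazarus, M. Pocchiola, G. Vegter, A. Verroust, \textit{Computing a canonical polygonal schema of an orientable triangulated surface} : Proc. Symposium on Computational Geometry (2001).

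[MaMi1] H. A. Masur, Y. N. Minsky, \textit{Geometry of the complex of curves I: Hyperbolicity} : Invent. Math. \textbf{138} (1999).

[MaMi2] H. A. Masur, Y. N. Minsky, \textit{Geometry of the complex of curves II: Hierarchical structure} : Geom. Funct. Anal. \textbf{10} (2000).

[Pen] R. C. Penner, \textit{A construction of pseudo-Anosov homeomorphisms} : Trans. Amer. Math. Soc. \textbf{310} (1988).

[PS] P. Przytycki, A. Sisto, \textit{A note on acylindrical hyperbolicity of mapping class groups} : Adv. Stud. Pure Math. \textbf{73} (2017).

[Sch] S. Schleimer, \textit{Polynomial-time word problems} : Comment. Math. Helv. \textbf{83} (2008).

[Sha] K. J. Shackleton, \textit{Tightness and computing distances in the curve complex} : arXiv:math/0412078; Geom. Dedicata \textbf{160} (2012).

[Vok] K. M. Vokes, \textit{Uniform quasiconvexity of the disc graphs in the curve graphs} : in ``Beyond hyperbolicity'', Cambridge University Press (2019).

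[Wa1] Y. Watanabe, \textit{Intersection numbers in the curve complex via subsurface projections} : arXiv:1407.3321.

[Wa2] Y. Watanabe, \textit{Intersection numbers in the curve graph with a uniform constant} : arXiv:1502.06367.

[We1] R. C. H. Webb, \textit{Combinatorics of tight geodesics and stable lengths} : Trans. Amer. Math. Soc. \textbf{367} (2015).

[We2] R. C. H. Webb, \textit{Uniform bounds for bounded geodesic image theorems} : J. Reine Angew. Math. \textbf{709} (2015).

\end{document}
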